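\documentclass[12pt]{amsart}
\calclayout
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\tj}{\tilde\jmath}
\newcommand{\tmu}{\tilde\mu}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title[Finite-energy solutions of the 3D Ginzburg-Landau equations]{Finite-energy linked vortex solutions of the 3D Ginzburg-Landau equations}
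\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Ginzburg-Landau (or abelian Higgs) equations in the whole space $\R^3$, without applied field, have infinitely many nontrivial solutions of finite energy whenever the Ginzburg-Landau parameter is large enough. Each solution is a ring made of a bundle of vortex loops, wrapped in a sheath of helical vortex lines that is linked with it, and is a local minimizer of the energy among the configurations with the same cyclic symmetry. The proof combines $\ve$-level estimates for an unbounded number of vortex lines, an isoperimetric analysis of a limiting problem, and a surgery argument that is sensitive to a single vortex line.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The problem and a short account of what is known}
We look for entire solutions of the three-dimensional Ginzburg-Landau equations
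\begin{equation}\label{GL}
-(\nabla_A)^2u=\frac1{\ve^2}u(1-|u|^2),\qquad \curl H=(iu,\nabla_Au)\qquad\text{in }\R^3,
\end{equation}
whose free energy
$$
F_\ve(u,A)=\int_{\R^3}e_\ve(u,A),\qquad e_\ve(u,A)=\frac12|\nabla_Au|^2+\frac1{4\ve^2}(1-|u|^2)^2+\frac12|H|^2,
$$
is finite. Here
\begin{itemize}
\item $u:\R^3\to\C$ is the order parameter, or Higgs field. Its zeros are the \emph{vortices}.
\item $A:\R^3\to\R^3$ is the potential of the magnetic field $H=\curl A$, and $\nabla_A=\nabla-iA$.
\item $(\cdot,\cdot)$ is the real scalar product of $\C$. The \emph{current} is $j(u,A)=(iu,\nabla_Au)$ and the \emph{vorticity} is $\mu(u,A)=\curl j(u,A)+H$.
\item $1/\ve$ is the Ginzburg-Landau parameter. Small values of $\ve$ describe strongly type-II superconductors.
\end{itemize}
The same equations govern the static fields of the abelian Higgs model.

In the plane, finite-energy solutions exist in every degree \cite{JT,BC}, and the limit $\ve\to0$ is described in detail in \cite{BBH,SS}. In 3D vortices are lines, which cost $\pi|\log\ve|$ per unit length to leading order \cite{Riv,JS,ABO}. Baldo, Jerrard, Orlandi, and Soner \cite{BJOS} found the limiting energy for a number of lines of order $|\log\ve|$. Rom\'an \cite{Rom} made the lower bound and the approximation of the vorticity quantitative in $\ve$, and this led to a precise description of the first vortex lines created by an applied field \cite{RSS}.

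In the known equilibria, something external prevents the lines from shrinking. They may be held by an applied field or by boundary data, by the shape of the sample \cite{MSZ,JMS}, or by the geometry of an ambient manifold \cite{PS}. They may also run off to infinity, as do the straight vortices and, in the model without magnetic field, the helices of \cite{DDMR}. The energy is then infinite.

It is natural to ask whether vortex lines can hold one another in place, that is, whether \eqref{GL} has a finite-energy solution other than the vacuum $|u|=1$, $\nabla_Au=0$, $H=0$. No topological invariant protects such a solution. Derrick's scaling argument \cite{Der,JT} excludes it in dimensions four and higher, but in 3D it only gives the identity
\begin{equation}\label{derrick}
\int_{\R^3}|H|^2=\int_{\R^3}|\nabla_Au|^2+\frac3{2\ve^2}(1-|u|^2)^2 .
\end{equation}
For the self-dual value $\ve=\sqrt2$, the maximum principle yields $|H|\leq\frac12(1-|u|^2)$ (see \cite{JT,PS}), and \eqref{derrick} leaves only the vacuum. For small $\ve$, a single loop collapses under its own tension. Knotted and linked solitons have therefore been sought in richer theories, such as the Faddeev model \cite{FN,LY}, two-component superconductors \cite{RGB}, and gauge theories with a Chern-Simons coupling \cite{EHN}. To the best of our knowledge, no nontrivial finite-energy solution of \eqref{GL} was known, for any value of $\ve$.

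\subsection{Existence of finite-energy solutions}
Let $(r,\phi,z)$ be cylindrical coordinates and let $\mathcal R$ be the rotation by $2\pi/n$ about the $z$-axis. We say that $(u,A)$ is \emph{$n$-symmetric} if $u\circ\mathcal R=u$ and $A\circ\mathcal R=\mathcal RA$. Our main result is the following.

\begin{theorem}[Finite-energy solutions]\label{Theorem1}
There exist $\ve_0,n_0,C>0$ such that, for any $\ve<\ve_0$ and any integer $n\geq n_0|\log\ve|$, the system \eqref{GL} has a smooth $n$-symmetric solution $(u,A)$ with
$$
C^{-1}n|\log\ve|\leq F_\ve(u,A)\leq Cn|\log\ve| .
$$
Moreover, $F_\ve(u,A)\leq F_\ve(u',A')$ for every $n$-symmetric $(u',A')$ such that $\|u'-u\|_{L^\infty}+\|u'-u\|_{H^1}+\|A'-A\|_{H^1}$ is sufficiently small.

In particular, for every $\ve<\ve_0$ there are infinitely many finite-energy solutions, no two of which are related by a gauge transformation and a rigid motion.
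\end{theorem}

To describe these solutions we use coordinates around the circle $\{r=R,\ z=z_0\}$. We set $x=(z-z_0,r-R)\in\R^2$, we let $\theta$ be the polar angle of $x$, and we use the direct frame $(e_1,e_2,e_3)=(e_z,e_r,e_\phi)$. The normalized average of a vector field $V$ is
\begin{equation}\label{average}
\overline V(x)=\frac1{\pi|\log\ve|}\int_0^{2\pi}(V\cdot e_1,V\cdot e_2,V\cdot e_3)\,d\phi .
\end{equation}
We write $D_t=\{|x|<t\}$.

\begin{theorem}[Shape of the solutions]\label{Theorem2}
There exist constants $a_0>d_0>0$ and $\sigma_0,h_0,\la_0>0$ such that the solutions of Theorem \ref{Theorem1} can be chosen with the following properties, as $\ve\to0$ and $n/|\log\ve|\to\infty$. For a suitable circle, of radius $R=(1+o(1))\frac{2n}{\sigma_0|\log\ve|}$,
\begin{enumerate}[leftmargin=*,font=\normalfont]
\item the averaged vorticity $\overline{\mu(u,A)}$ converges, in the sense of distributions, to
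\begin{equation}\label{mustar}
\mu_*=h_0\one_{D_{a_0-d_0}}\,e_3+(\sigma_0e_\theta+\la_0e_3)\,\mathcal H^1\llcorner\partial D_{a_0},
\end{equation}
\item and there are $t_1\in(a_0-d_0,a_0)$ and $t_2>a_0$ such that $|u|\geq3/4$ on the tori $\{|x|=t_1\}$ and $\{|x|=t_2\}$. The winding number of $u$ along the meridians of the first torus is $\big(\frac14h_0(a_0-d_0)^2+o(1)\big)|\log\ve|$, and the winding numbers along the parallels of the two tori differ by exactly $n$.
\end{enumerate}
\end{theorem}

Thus the solution has a core of about $|\log\ve|$ parallel loops, surrounded by a sheath of lines that turn $n$ times around it.

\begin{remark}
These are stationary states of the Ginzburg-Landau gradient flow and of the relativistic abelian Higgs equations. For small $\ve$, finite-energy data for these evolutions therefore need not relax to the vacuum.
\end{remark}

\begin{remark}
We prove stability only with respect to $n$-symmetric perturbations, and the symmetry is used in an essential way. We do not determine the largest possible $\ve_0$. The self-dual case shows that some restriction on $\ve$ is needed.
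\end{remark}

\subsection{A word about the proof}
Let us first explain informally why an equilibrium should exist. We measure fields in units of $\frac12|\log\ve|$, the first critical field of the bulk material. Consider a thin ring of length $\ell$ and thickness $a$, both much larger than the penetration depth. Its core carries a flux $\Phi$, and its sheath carries a flux $\Psi$, proportional to $n$, around the core. The energy is approximately a multiple of
$$
\ell\,\Phi+\frac{\ell\,\Phi^2}{2\pi a^2}+\frac{\pi a\,\Psi^2}{2\ell}.
$$
The three terms are the tension of the core, its magnetic pressure, and the magnetic energy of the sheath. The sheath squeezes the core, and the core pulls the turns of the sheath together. The sum has a nondegenerate minimum in $(a,\ell)$, at which the field in the core is $\Phi/(\pi a^2)=2$.

Two mechanisms could destroy this equilibrium. First, the sheath could spread out. This is prevented by the symmetry. When $n\gg|\log\ve|$, the flux around the core is described in the limit by an \emph{integer-valued} stream function, and the limiting problem is no longer convex. We show that it has a strict local minimizer, using the Riesz rearrangement inequality and the method of interior parallels of Makai, Sz.-Nagy, Payne, and Weinberger \cite{SzN,PW}.

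Second, the loops of the core could escape through the sheath one at a time. There is a barrier against this, because a loop that merges with the helical lines loses most of its tension. However, the barrier is of order $1$ per period, while the energy per period is of order $|\log\ve|$. It is invisible to $\Gamma$-convergence, so the scheme of \cite{KS,MSZ,JMS} for producing local minimizers is not enough. We add to the energy a penalization of the flux, which acts only on vortices that meet finitely many thin shells around the ring. We then remove all vortices near a shell by surgery, and estimate the gain with an error that is an arbitrary negative power of $|\log\ve|$. This is where the $\ve$-level estimates of \cite{Rom} are used. It follows that the shells contain no vortices, and that the penalized minimizer solves \eqref{GL}.

\subsection*{Outline of the paper}
In Section \ref{Sec:Prelim} we fix the notation and state the $\ve$-level estimate in the form we need. In Section \ref{Sec:Limit} we study the limiting problem. In Section \ref{Sec:Bounds} we prove lower and upper bounds for the energy. In Section \ref{Sec:Pen} we introduce the penalized problem, and in Section \ref{Sec:Surgery} we show that its minimizers have no vortices in the shells. Theorems \ref{Theorem1} and \ref{Theorem2} are proved in Section \ref{Sec:Main}.

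\section{Preliminaries}\label{Sec:Prelim}

\subsection{Notation}
We write $L=|\log\ve|$. We work along an arbitrary sequence with $\ve\to0$ and $n/L\to\infty$. It suffices to prove the theorems for all late terms of a subsequence, so we extract subsequences freely. Constants are independent of $\ve$ and $n$. A quantity is called \emph{negligible} if it is $O(\ve^\alpha)$ for some fixed $\alpha>0$.

To a \emph{center} $(R,z_0)$ we associate the number
$$
\sigma=\frac{2n}{LR},
$$
which will stay in a compact subset of $(0,\infty)$. Then $R\to\infty$, and one period of the circle has length $2\pi R/n=4\pi/(\sigma L)$. Sets, functions, and $\R^3$-valued fields in the $x$-plane are identified with axisymmetric objects in $\R^3$, by means of the frame $(e_1,e_2,e_3)$. For such a field $\zeta$, \eqref{average} gives
\begin{equation}\label{avg}
\frac1n\int_{\R^3}\zeta\cdot V=\frac{2\pi}\sigma\int_{\R^2}\zeta\cdot\overline V\,\frac rR\,dx .
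\end{equation}
In the plane, $\curl$ is computed with $\partial_3=0$, and $\nabla^\perp=(\partial_2,-\partial_1)$. We denote by $G$ and $Y$ the fundamental solutions of $-\Delta+1$ in $\R^2$ and $\R^3$. Thus $Y(y)=e^{-|y|}/(4\pi|y|)$, and $G$ is the integral of $Y$ along lines. It is positive, radially decreasing, and square integrable.

Configurations belong to $H^1_{\rm loc}\times H^1_{\rm loc}$. A finite-energy $n$-symmetric configuration can be put in the Coulomb gauge, $\diver A=0$ and $A\in L^6$, without losing its symmetry.

\subsection{The truncated vorticity}
Fix a smooth function $\omega:[0,\infty)\to(0,\infty)$ with $\omega(t)=1/t$ for $t\geq1/4$, and define
$$
\tj(u,A)=\omega(|u|^2)\,j(u,A),\qquad \tmu(u,A)=\curl\tj(u,A)+\curl A .
$$
Where $|u|\geq1/2$, the field $\tj+A$ is the gradient of the phase of $u$. A direct computation shows that
\begin{equation}\label{trunc}
|\tmu|\leq Ce_\ve(u,A)\one_{\{|u|\leq1/2\}},\qquad \tmu(u,A+w)-\tmu(u,A)=\curl\big((1-|u|^2\omega)w\big).
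\end{equation}
Replacing $u$ by $u/\max(1,|u|)$ decreases the energy and leaves $\tj$ unchanged. If $|u|\leq1$, then $|\tj-j|\leq C(1-|u|^2)|\nabla_Au|$. Suppose in addition that the energy per period, the field $w$, and the $C^{0,1}$ norm of a test field are bounded by powers of $L$. Then replacing $\tmu$ by $\mu$, or $A$ by $A+w$, changes the integral per period of the vorticity against the test field by a negligible amount. We use this without further comment.

\subsection{The \texorpdfstring{$\ve$}{epsilon}-level estimate}
We rely on \cite[Theorem 1.2]{Rom}, applied in the unit cube $\mathcal C$. Let $m,k>0$ and $q=\frac32(m+k)$. If $\ve$ is small and $F:=\int_{\mathcal C}e_\ve(u,A)\leq L^m$, then there is a polyhedral $1$-current $\nu_\ve$ such that
\begin{equation}\label{roman}
2F\geq|\nu_\ve|(\mathcal C_\ve)(L-C\log L)-CL^{-k},\qquad \|\mu(u,A)-\nu_\ve\|_{C_0^{0,1}(\mathcal C)^*}\leq C(F+1)L^{-q},
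\end{equation}
where $\mathcal C_\ve=\{y\in\mathcal C\ |\ \dist(y,\partial\mathcal C)\geq2L^{-q}\}$. It is convenient to set
$$
e'_\ve(u,A)=\frac12|\nabla_Au|^2+\frac1{4\ve^2}(1-|u|^2)^2+\frac1L|\curl A|^2\leq e_\ve(u,A).
$$

\begin{lemma}\label{Lemma:level}
Fix $K\geq1$. Let $U\subset\{|x|\leq K\}$ be open and axisymmetric, and let $(u,A)$ be $n$-symmetric in $U$, with $|u|\leq1$ and $\frac1n\int_Ue'_\ve(u,A)\leq L^K$. Let $\zeta$ be an $n$-symmetric vector field with $\|\zeta\|_{C^{0,1}}\leq L^K$, supported in $U$ at distance at least $L^{-K}$ from $\partial U$. Then
$$
\frac L2\left|\frac1n\int\zeta\cdot\tmu(u,A)\right|\leq(1+o(1))\|\zeta\|_\infty\,\frac1n\int_Ue'_\ve(u,A)+L^{-K},
$$
where $o(1)$ depends only on $\ve$ and $K$.
\end{lemma}

\begin{proof}
Tile $\R^3$ by cubes of side $\ell=L^{-K-1}$, and enlarge each of them by the factor $1+1/L$. Take a partition of unity whose functions have gradients bounded by $CL/\ell$ and are supported in the enlarged cubes, at distance at least $\ell/(4L)$ from their boundaries. Keep only the cubes that meet $\supp\zeta$. By averaging over translations of the tiling, we may assume that the integrals of $e'_\ve$ over these cubes add up to at most $(1+1/L)^3\int_Ue'_\ve$.

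Rescale each cube to unit size. The new small parameter is of order $\ve/\ell$, and the absolute value of its logarithm is $L-O(\log L)$. The rescaled energy is at most $\ell^{-1}\int e'_\ve$, because the magnetic term acquires a factor of order $\ell^2$. Since the cube is smaller than a period, this is at most $L^{2K+1}$. We apply \eqref{roman} to each piece of $\zeta$ and sum. There are at most $Cn\ell^{-3}$ cubes, so the errors add up to less than $\frac12nL^{-K}$ if $k$ is large enough.
\end{proof}

\section{The limiting problem}\label{Sec:Limit}

For $\sigma>0$, let $\M_\sigma$ be the set of finite $\R^3$-valued measures on $\R^2$ of the form
$$
\mu=(\sigma\nabla^\perp\psi,\nu),\qquad \psi\in BV(\R^2,\Z).
$$
We define
\begin{equation}\label{defE}
\E(\mu)=|\mu|(\R^2)+\frac12\langle\mu,G*\mu\rangle=|\mu|(\R^2)+\frac{\sigma^2}2Q(\psi)+\frac12\langle\nu,G*\nu\rangle,
\end{equation}
where $Q$ is the nonnegative quadratic form
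$$
Q(\psi)=\langle\nabla\psi,G*\nabla\psi\rangle=\int_{\R^2}\psi^2-\langle\psi,G*\psi\rangle .
$$
We will see that the energy per period behaves like $\pi L\,\E(\mu)/\sigma$.

\subsection{Radial states}
Given $h>0$ and $0<d<a$, let $b$ be the continuous function, tending to $0$ at infinity, such that
$$
b(t)=h\ \text{ for }t\leq a-d,\qquad b'(a-d)=0,\qquad b''+\frac{b'}t=b\ \text{ in }(a-d,a)\cup(a,\infty).
$$
It increases on $(a-d,a)$ and decreases on $(a,\infty)$. Set $\la=b'(a^-)-b'(a^+)>0$ and $c=1+h$. Then
$$
\nu:=(-\Delta+1)\,b(|x|)=h\one_{D_{a-d}}+\la\,\mathcal H^1\llcorner\partial D_a .
$$
We call $(\sigma\nabla^\perp\one_{D_a},\nu)$ a \emph{radial state with parameters} $(a,\sigma,\Phi)$ if
\begin{equation}\label{radial}
c-b(a)=\frac\la{\sqrt{\sigma^2+\la^2}},\qquad \pi(a-d)^2h+2\pi a\la=\Phi .
\end{equation}
We denote its energy by $\sigma J(a,\sigma,\Phi)$. With the modified Bessel functions $I_k,K_k$, we have $Q(\one_{D_a})=2\pi a^2I_1(a)K_1(a)$, and therefore
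\begin{equation}\label{J1}
\sigma J=\pi(a-d)^2\Big(h+\frac{h^2}2\Big)+2\pi a\Big(\sqrt{\sigma^2+\la^2}+\frac{\la b(a)}2\Big)+\pi\sigma^2a^2I_1(a)K_1(a).
\end{equation}
Let $T=\sigma^2/\sqrt{\sigma^2+\la^2}$. By \eqref{radial}, the mass of the radial state is $2\pi aT+\int(c-b)\,d\nu$. Since $\int b\,d\nu=\|b\|^2_{H^1(\R^2)}$, we also have
\begin{equation}\label{J2}
\sigma J=2\pi aT+\frac{\sigma^2}2Q(\one_{D_a})+c\,\Phi-\frac12\|b\|^2_{H^1(\R^2)} .
\end{equation}
Finally, we define
$$
\epsilon(t)=b'(a+t)^2+b(a+t)^2-h^2\one_{\{t<0\}} .
$$
This function is nonnegative, and it vanishes for $t<-d$.

\begin{lemma}\label{Lemma:radial}
There exist $(a_0,\sigma_0,\Phi_0)$ and a smooth family of radial states, defined for $(a,\sigma,\Phi)$ near $(a_0,\sigma_0,\Phi_0)$, such that at this point
\begin{enumerate}[leftmargin=*,font=\normalfont]
\item the function $(a,\sigma)\mapsto J(a,\sigma,\Phi_0)$ has a nondegenerate local minimum,
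\item the number $c_0:=\sigma_0\partial_\Phi J$ satisfies $|c_0-c|<\frac1{10}$,
\item $d>\frac1{10}$, and $|b(t)-c|<\frac25$ for $|t-a_0|\leq\frac1{10}$,
\item $T>\frac12\int_\R\epsilon(t)\,dt$,
\item and $G*\one_{D_{a_0}}>\frac12$ on $\overline D_{a_0-1/20}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $\tau>0$ we write
$$
a=\frac\alpha{\tau^2},\qquad\sigma=\frac\varsigma\tau,\qquad\Phi=\frac{2\pi\gamma}{\tau^4},
$$
with $(\alpha,\varsigma,\gamma)$ near $(1,\sqrt8,1)$. The asymptotic expansions of the Bessel functions can be differentiated. Hence $K_1(a)/K_0(a)$ and $2aI_1(a)K_1(a)$ are smooth functions of $1/a$ up to $1/a=0$, where both equal $1$. It follows that $b(a)$ and $\la$ are smooth functions of $(1/a,h,d)$, equal to $h\cosh d$ and $he^d$ at $1/a=0$. After multiplying the second equation by $\tau^4$, the system \eqref{radial} is smooth up to $\tau=0$, where it reads
$$
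1+h=h\cosh d,\qquad\alpha^2h=2\gamma .
$$
The implicit function theorem gives a smooth solution $(h,d)$ near $(2,\operatorname{arcosh}\frac32)$. By \eqref{J1}, the function $\tau^3J/\pi$ is smooth up to $\tau=0$, where it equals
$$
\frac{\varsigma\alpha}2+\frac{2\gamma}\varsigma+\frac{2\gamma^2}{\varsigma\alpha^2}.
$$
For $\gamma=1$, this function has a positive definite Hessian in $(\log\alpha,\log\varsigma)$ and a critical point at $(\alpha,\varsigma)=(1,\sqrt8)$. This proves (1) for small $\tau$.

At the minimum, as $\tau\to0$, both $c$ and $\sigma\partial_\Phi J$ tend to $3$, and $d\to\operatorname{arcosh}\frac32>0.96$. Moreover $b(a+t)$ tends to $3e^{-t}$ for $t\geq0$, and to $2\cosh(d+t)$ for $-d\leq t\leq0$. Both expressions lie between $2.7$ and $3$ when $|t|\leq\frac1{10}$. This gives (2) and (3). Item (4) holds because $T\to\infty$ while $\int\epsilon$ stays bounded. Finally, $G*\one_{D_a}$ is radially decreasing, and its value at $|x|=a-\frac1{20}$ tends to $1-\frac12e^{-1/20}$. We fix $\tau$ small enough.
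\end{proof}

From now on $\mu_*$ denotes the radial state with parameters $(a_0,\sigma_0,\Phi_0)$. It has the form \eqref{mustar}. We set
$$
H_*=G*\mu_*,\qquad j_*=\curl H_* .
$$
These fields are smooth outside $\supp\mu_*$. The third component of $H_*$ is $b(|x|)$, and its planar part $H_*'$ is a radial function times $e_\theta$.

\subsection{The penalization}
Here $b$ and $c$ refer to $\mu_*$. By Lemma \ref{Lemma:radial} (3), and since $b$ decreases to $0$, we can approximate $b/c$ on $[a_0-\frac1{10},\infty)$, with error less than $9/(20c)$, by a step function that goes down from $1$ to $0$ and has finitely many jumps, at radii $\tau_i>a_0+\frac1{10}$. We smooth out the jumps in the \emph{shells}
$$
\Sigma_i=\{||x|-\tau_i|\leq\de\}.
$$
For small $\de>0$ we obtain a smooth, radial, compactly supported function $\chi$, with values in $[0,1]$, which equals $1$ on $D_{a_0+1/10}$, is locally constant outside the shells, and satisfies
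\begin{equation}\label{chi}
|b(|x|)-c\chi(x)|\leq\tfrac12\qquad\text{for }|x|\geq a_0-\tfrac1{10}.
\end{equation}
We take $\de$ so small that the annuli $U_i=\{||x|-\tau_i|<6\de\}$ are disjoint, that they do not meet $D_{a_0+1/10}$, and that
\begin{equation}\label{pol}
|H_*'-c_i\nabla\theta|\leq\tfrac1{10}\qquad\text{in }U_i
\end{equation}
for suitable constants $c_i$. We also fix a radial function $\chi_0\in C_c^\infty(D_{a_0+1/20})$, equal to $1$ near $\overline D_{a_0}$.

For a field $\mu=(\mu_1,\mu_2,\mu_3)$ we define its flux, its moment, and the penalization by
$$
\Phi(\mu)=\int\chi\,\mu_3,\qquad\mathbf m(\mu)=\int\chi_0\,x\,\mu_3,\qquad\Pi(\mu)=\Theta(\Phi(\mu))+|\mathbf m(\mu)|^2,
$$
where
$$
\Theta(\Phi)=-\frac{c_0}{\sigma_0}(\Phi-\Phi_0)+M(\Phi-\Phi_0)^2 .
$$
By Lemma \ref{Lemma:radial} (1) and (2), we can fix $M$ so large that $J+\Theta$ has a strict local minimum at $(a_0,\sigma_0,\Phi_0)$. Note that $\Pi$ is bounded below. The limiting functional is
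$$
\F(\sigma,\mu)=\frac{\E(\mu)}\sigma+\Pi(\mu),\qquad\mu\in\M_\sigma .
$$

\subsection{Strict local minimality}

\begin{proposition}\label{Prop:limit}
There exist $\de_0\in(0,\sigma_0/2)$ and $\zeta_1,\dots,\zeta_{k_0}\in C_c^\infty(\R^2,\R^3)$ such that $(\sigma_0,\mu_*)$ is the unique minimizer of $\F$ among the pairs $(\sigma,\mu)$, with $\mu\in\M_\sigma$, that satisfy
\begin{equation}\label{nbhd}
|\sigma-\sigma_0|\leq\de_0,\qquad|\langle\mu-\mu_*,\zeta_k\rangle|\leq\de_0\quad\text{for }k=1,\dots,k_0 .
\end{equation}
\end{proposition}

\begin{proof}
Suppose not. The mass is bounded on the sublevel sets of $\F$. Using a dense sequence of test fields, we find a sequence $(\sigma,\mu)\neq(\sigma_0,\mu_*)$ with
$$
\sigma\to\sigma_0,\qquad\mu\rightharpoonup\mu_*,\qquad\F(\sigma,\mu)\leq\F(\sigma_0,\mu_*).
$$
We omit its index, and write $\mu=(\sigma\nabla^\perp\psi,\nu)$.

\step{Step 1. The main curve.}
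We have $\Pi(\mu)\to\Pi(\mu_*)$, and both terms of $\E$ are lower semicontinuous. Hence $|\mu|(\R^2)\to|\mu_*|(\R^2)$. By Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP}, the measures $|\nabla\psi|$ converge to $\mathcal H^1\llcorner\partial D_{a_0}$, together with their total masses. In particular $\psi\to\one_{D_{a_0}}$ in $L^1_{\rm loc}$.

Applying \cite{ACMM} to the level sets of $\psi$, we write $\psi$ as a sum of terms $\pm\one_{{\rm int}\,\gamma}$, where the $\gamma$'s are rectifiable Jordan curves and $|\nabla\psi|=\sum\mathcal H^1\llcorner\gamma$. Fix $\eta>0$. The set of radii $t$ such that $|t-a_0|>\eta$ and $\partial D_t$ meets one of the curves has measure at most $|\nabla\psi|(\{||x|-a_0|>\eta\})=o(1)$. Thus there are circles that meet no curve, with radii $a_0-o(1)$ and $a_0+o(1)$, on which $\psi=1$ and $\psi=0$ respectively. Some positive curve $\gamma_0$ separates them. Its length is at least $2\pi a_0-o(1)$, so the other curves have total length $o(1)$.

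Let $\Omega$ be the interior of $\gamma_0$, and define $a$ by $|\Omega|=\pi a^2$. Then $a\to a_0$. Choose one more circle that meets no curve, with radius $t_0\in(a_0-\frac1{10},a_0-\frac1{20})$. Grouping the small curves that lie inside and outside it, we get
$$
\psi=\one_\Omega+\psi_{\rm in}+\psi_{\rm out},\qquad|\nabla\psi|=\mathcal H^1\llcorner\gamma_0+|\nabla\psi_{\rm in}|+|\nabla\psi_{\rm out}| .
$$
The functions $\psi_{\rm in},\psi_{\rm out}$ are integer-valued. By the Sobolev inequality, each of them satisfies
\begin{equation}\label{sob}
\|\psi_\bullet\|_{L^1}\leq\|\psi_\bullet\|_{L^2}^2\leq C|\nabla\psi_\bullet|(\R^2)^2=o(1)\,|\nabla\psi_\bullet|(\R^2).
\end{equation}

\step{Step 2. The energy of the sheath.}
Let $f=\one_\Omega+\psi_{\rm in}$. Since $Q(\psi_{\rm out})\geq0$, and since $f-G*f$ is bounded outside $D_{t_0}$, we have
$$
Q(\psi)\geq Q(f)+2\int\psi_{\rm out}(f-G*f)\geq Q(f)-o(1)|\nabla\psi_{\rm out}|(\R^2).
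$$
Next,
$$
Q(f)=Q(\one_\Omega)+2\int\psi_{\rm in}(1-G*\one_\Omega)+\int\psi_{\rm in}^2-\langle\psi_{\rm in},G*\psi_{\rm in}\rangle .
$$
By Lemma \ref{Lemma:radial} (5), $0\leq1-G*\one_\Omega\leq\frac12-\kappa$ on $D_{t_0}$, for a fixed $\kappa>0$. The last term is at most $\|G\|_{L^2}\|\psi_{\rm in}\|_{L^2}\|\psi_{\rm in}\|_{L^1}=o(1)\int\psi_{\rm in}^2$. We use $|\psi_{\rm in}|\leq\psi_{\rm in}^2$, and the Riesz rearrangement inequality, which gives $Q(\one_\Omega)\geq Q(\one_{D_a})$. We obtain
\begin{equation}\label{Qbound}
Q(\psi)\geq Q(\one_{D_a})+\kappa\int\psi_{\rm in}^2-o(1)|\nabla\psi_{\rm out}|(\R^2).
\end{equation}

\step{Step 3. The energy of the core.}
Let $\Phi=\Phi(\mu)$. In the rest of the proof, $b,c,h,T,\epsilon$ refer to the radial state with parameters $(a,\sigma,\Phi)$. Let $s$ be the signed distance to $\gamma_0$, negative in $\Omega$, and set
$$
v(x)=b(a+s(x)).
$$
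Then $v$ converges uniformly to the third component of $H_*$. By \eqref{chi}, $|v-c\chi|\leq\frac35$ outside $D_{a_0-1/10}$. Inside that disc, $\chi=1$ and $c-1\leq v\leq c$. The function $w=\sqrt{1-(v-c\chi)^2}$ is therefore well defined. It is at least $\frac45$ outside $D_{t_0}$, and $\sigma w=T$ on $\gamma_0$, by \eqref{radial}. The Cauchy-Schwarz inequality gives $|\mu|\geq\sigma w|\nabla\psi|+(c\chi-v)\nu$. Hence
$$
|\mu|(\R^2)\geq T|\gamma_0|+\tfrac45\sigma|\nabla\psi_{\rm out}|(\R^2)+c\,\Phi-\int v\,d\nu .
$$
On the other hand,
$$
\tfrac12\langle\nu,G*\nu\rangle=\int v\,d\nu-\tfrac12\|v\|_{H^1}^2+\tfrac12\|G*\nu-v\|^2_{H^1}.
$$
We now use the inequality of Sz.-Nagy \cite{SzN} for the parallel sets of a rectifiable Jordan curve. It states that $\mathcal H^1(\{s=t\})\leq|\gamma_0|+2\pi t$ for almost every $t$ larger than minus the inradius of $\Omega$. Since $\epsilon\geq0$, the co-area formula yields
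$$
\|v\|_{H^1}^2=h^2|\Omega|+\int\epsilon(t)\mathcal H^1(\{s=t\})\,dt\leq\|b\|^2_{H^1(\R^2)}+(|\gamma_0|-2\pi a)\int\epsilon .
$$

\step{Step 4. Conclusion.}
We add these estimates to \eqref{Qbound} and compare with \eqref{J2}. For late terms of the sequence,
\begin{multline*}
\E(\mu)\geq\sigma J(a,\sigma,\Phi)+\Big(T-\frac12\int\epsilon\Big)(|\gamma_0|-2\pi a)\\
+\frac{\kappa\sigma^2}2\int\psi_{\rm in}^2+\frac\sigma2|\nabla\psi_{\rm out}|(\R^2)+\frac12\|G*\nu-v\|_{H^1}^2 .
\end{multline*}
All the terms after the first are nonnegative, by Lemma \ref{Lemma:radial} (4) and the isoperimetric inequality. Recall that $J+\Theta$ has a strict local minimum at $(a_0,\sigma_0,\Phi_0)$, with value $\F(\sigma_0,\mu_*)$. The inequality $\F(\sigma,\mu)\leq\F(\sigma_0,\mu_*)$ thus forces $(a,\sigma,\Phi)=(a_0,\sigma_0,\Phi_0)$ and $\mathbf m(\mu)=0$, and all the other terms vanish. So $\gamma_0$ is a circle, and $\mu$ is the translate of $\mu_*$ by some small $x_0$. Finally $\mathbf m(\mu)=\Phi_0x_0$, so $x_0=0$. This is a contradiction.
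\end{proof}

\section{Lower and upper bounds for the energy}\label{Sec:Bounds}

The next two results are in the spirit of the mean-field limits of \cite{SS,BJOS}. The new feature is that the stream function takes integer values.

\begin{proposition}[Lower bound]\label{Prop:lower}
Let $(u,A)$ be $n$-symmetric, with $|u|\leq1$ and $F_\ve(u,A)\leq CnL$, and assume that $2n/(LR)\to\sigma>0$. Then, up to extraction, $\overline{\tmu}\to\mu_0\in\M_\sigma$ in the sense of distributions, and
\begin{equation}\label{liminf}
\liminf\frac{F_\ve(u,A)}{\pi nL}\geq\frac{\E(\mu_0)}\sigma .
\end{equation}
If $F_\ve(u,A)/(\pi nL)\to\E(\mu_0)/\sigma$, then $\overline H$ and $\overline{j}$ converge weakly in $L^2_{\rm loc}$ to $H_0=G*\mu_0$ and $j_0=\curl H_0$. In this case, for any bounded open set $U\subset\R^2$ whose closure does not meet $\supp\mu_0$,
\begin{equation}\label{small}
\frac1n\int_Ue'_\ve\Big(u,A+\frac L2j_0\Big)=o(L).
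\end{equation}
\end{proposition}

\begin{proof}
\step{Step 1. Lower bound by duality.}
The fields $\overline j$ and $\overline H$ are bounded in $L^2_{\rm loc}$. Let $j_0,H_0$ be their weak limits. Then $\overline\tmu\to\mu_0:=\curl j_0+H_0$. Let $\zeta,w\in C_c^\infty(\R^2,\R^3)$, with $|\zeta|\leq1$, and set $a=A+\frac L2w$. We have
$$
\frac12|\nabla_Au|^2=\frac12|\nabla_au|^2+\frac L2w\cdot j(u,A)-\frac{L^2}8|w|^2|u|^2,
$$
and $\frac1{nL}\int|\curl a|^2=O(1)$. Let $U$ be a bounded open set, possibly empty, at positive distance from $\supp\zeta$. We apply Lemma \ref{Lemma:level} to $(u,a)$, in a neighborhood of $\supp\zeta$ that does not meet $U$. Using \eqref{avg}, we find
\begin{equation}\label{dual}
\frac{F_\ve(u,A)}{\pi nL}\geq\frac1{\pi nL}\int_Ue'_\ve(u,a)+\frac1\sigma\left(\langle\mu_0,\zeta\rangle+\int w\cdot j_0-\frac{|w|^2}2+\frac{|H_0|^2}2\right)-o(1).
\end{equation}
Taking the supremum over $\zeta$ and $w$, we see that $\mu_0$ is a finite measure, that $j_0,H_0\in L^2$, and that the lower limit in \eqref{liminf} is at least
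$$
\frac1\sigma\Big(|\mu_0|(\R^2)+\frac12\int|j_0|^2+|H_0|^2\Big).
$$
Testing $\mu_0=\curl j_0+H_0$ with $G*\mu_0$, which is divergence-free, gives $\int|j_0|^2+|H_0|^2\geq\langle\mu_0,G*\mu_0\rangle$. Equality holds only if $H_0=G*\mu_0$ and $j_0=\curl H_0$. This proves \eqref{liminf}. In the case of equality, we use \eqref{dual} with $\langle\mu_0,\zeta\rangle$ close to $|\mu_0|(\R^2)$, and with $w$ close to $j_0$ in $L^2$ and equal to it on $U$. This gives \eqref{small}.

\step{Step 2. Integrality.}
Define
\begin{equation}\label{psieps}
\psi_\ve(x)=\frac1{2\pi}\int_0^{2\pi/n}(\tj+A)\cdot e_3\;r\,d\phi .
\end{equation}
Then $(\overline\tmu_1,\overline\tmu_2)=\frac{2n}{Lr}\nabla^\perp\psi_\ve$. By symmetry, $\psi_\ve(x)$ is an integer if $|u|>1/2$ on the circle through $x$. Otherwise, the integral of $e_\ve$ over one period of that circle is at least $1/(C\ve)$. Hence, in a given disc, $\psi_\ve$ is integer-valued outside a set of measure $O(\ve L)$.

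By \eqref{trunc}, $\|\nabla\psi_\ve\|_{L^1}\leq CL$ in this disc. So mollifying $\psi_\ve$ at the scale $L^{-2}$ changes it by $O(1/L)$ in $L^1$. By Lemma \ref{Lemma:level}, the mollified functions have locally bounded variation, uniformly in $\ve$. After subtracting integer constants, $\psi_\ve$ therefore converges in $L^1_{\rm loc}$ to an integer-valued function $\psi$, and $(\mu_{0,1},\mu_{0,2})=\sigma\nabla^\perp\psi$. As $\nabla\psi$ is a finite measure, $\psi$ differs by an integer from a function in $L^2$, which is then in $L^1$. Thus $\mu_0\in\M_\sigma$.
\end{proof}

\begin{proposition}[Upper bound]\label{Prop:upper}
For $R=2n/(\sigma_0L)$, there are $n$-symmetric configurations such that $\overline\tmu\to\mu_*$ and
$$
\limsup\frac{F_\ve(u,A)}{\pi nL}\leq\frac{\E(\mu_*)}{\sigma_0}.
$$
\end{proposition}

\begin{proof}
Let $\Gamma$ be the union of the following closed curves, oriented by increasing $\phi$:
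\begin{itemize}
\item the circles through the points of a square lattice of mesh $(4\pi/(h_0L))^{1/2}$ that lie in $D_{a_0-d_0}$;
\item the torus link $\{|x|=a_0,\ q\theta-n\phi\in2\pi\Z\}$, where $q=\lfloor La_0\la_0/2\rfloor$.
\end{itemize}
It is invariant under $\mathcal R$, its curvature is bounded, and distinct strands are at distance at least $4\rho$ from each other, with $\rho=1/(CL)$. Let $m$ be the vector measure $2\pi\Gamma$. Then
$$
\overline m\to\mu_*,\qquad\frac{|\Gamma|}n\to\frac{|\mu_*|(\R^2)}{\sigma_0},\qquad|m|(B(y,t))\leq CLt^2\quad\text{for }t\geq\rho .
$$
Let $H=Y*m$, and let $A$ be its Coulomb potential. Since $\curl(\curl H+A)=m$, there is an $S^1$-valued map $e^{i\varphi}$ on $\R^3\setminus\Gamma$ with $\nabla\varphi=\curl H+A$. The ratio $e^{i\varphi\circ\mathcal R}/e^{i\varphi}$ is constant, and it equals $1$ on the axis. We set
$$
u=\min(1,t/\ve)\,e^{i\varphi},\qquad t=\dist(\cdot,\Gamma).
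$$
Then $(u,A)$ is $n$-symmetric, $\overline\tmu\to\mu_*$, and
$$
F_\ve(u,A)\leq\frac12\int_{\{t>\ve\}}|\curl H|^2+\frac12\int|H|^2+\frac12\int_{\{t<\ve\}}\frac{t^2}{\ve^2}|\curl H|^2+C|\Gamma| .
$$

Let $\eta$ be a radial mollifier supported in $B(0,\rho)$, normalized so that $Y*\eta=Y$ outside that ball. Its mass is $1+O(\rho^2)$. Let $m_1=m*\eta$ and $H_1=Y*m_1$. The growth bound on $|m|$ gives $|H_1|\leq CL$ and $|\curl H_1|\leq CL\log L$. The difference $H-H_1$ is supported in $\{t\leq\rho\}$. Comparing each strand with its tangent line, we find
$$
|H-H_1|\leq C\log\frac{2\rho}t,\qquad|\curl(H-H_1)|\leq\frac1t+\frac C{\sqrt{\rho t}} .
$$
Integrating in the tubes around the strands, we obtain
$$
F_\ve(u,A)\leq\pi|\Gamma|\log\frac\rho\ve+C|\Gamma|\log L+\frac12\iint Y(y-y')\,m_1(y)\cdot m_1(y') .
$$
In the double integral, the pairs at distance less than $s$ contribute at most $CsL|\Gamma|\leq CsnL$, again by the growth bound. For the other pairs we pass to the limit by weak convergence, using the exponential decay of $Y$. Letting $s\to0$, we conclude that the last term is $\frac{\pi nL}{2\sigma_0}(\langle\mu_*,G*\mu_*\rangle+o(1))$.
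\end{proof}

\section{The penalized problem}\label{Sec:Pen}

\subsection{Minimizers and their equations}
We minimize
$$
\F_\ve=\frac{F_\ve(u,A)}{\pi nL}+\Pi\big(\overline{\tmu(u,A)}\big)
$$
over all $n$-symmetric configurations \emph{and all centers} $(R,z_0)$ such that the pair $(\sigma,\overline\tmu)$ satisfies \eqref{nbhd}. This class is not empty, by Proposition \ref{Prop:upper}.

Along a minimizing sequence we may assume that $z_0=0$, that $|u|\leq1$, and that $A$ is in the Coulomb gauge. The sequence is then bounded in $H^1_{\rm loc}$. The energy is weakly lower semicontinuous, and the integrals of $\tmu$ against test fields are weakly continuous. So a minimizer exists. In the rest of the paper $(u,A)$ denotes such a minimizer, with $|u|\leq1$.

By Proposition \ref{Prop:upper}, $\limsup\F_\ve\leq\F(\sigma_0,\mu_*)$. In particular $F_\ve(u,A)\leq CnL$. Propositions \ref{Prop:lower} and \ref{Prop:limit} now give
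\begin{equation}\label{conv}
\sigma\to\sigma_0,\qquad\overline\tmu\to\mu_*,\qquad\frac{F_\ve(u,A)}{\pi nL}\to\frac{\E(\mu_*)}{\sigma_0}.
\end{equation}
Thus the constraints \eqref{nbhd} are not saturated, and \eqref{small} holds with $j_0=j_*$. We write $A_*=A+\frac L2j_*$.

Note that $\Phi(\overline\tmu)=\frac1{\pi L}\int\chi\nabla\phi\cdot\tmu$, with a similar formula for $\mathbf m$. Averaging variations over the finite symmetry group, we see that $(u,A)$ is a critical point of $F_\ve-\int\beta\cdot\tmu$, where
$$
\beta=-n\big(\Theta'(\Phi)\chi+2\chi_0\,\mathbf m\cdot x\big)\nabla\phi .
$$
We have $|\curl\beta|\leq CL$, and $\curl\beta$ vanishes outside the shells and $\supp\chi_0$. The Euler-Lagrange equations are
\begin{equation}\label{EL}
\begin{aligned}
-(\nabla_A)^2u&=\ve^{-2}u(1-|u|^2)-2i\,(\omega+|u|^2\omega')\,\curl\beta\cdot\nabla_Au,\\
\curl H&=j+(1-|u|^2\omega)\curl\beta ,
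\end{aligned}
\end{equation}
where $\omega$ and $\omega'$ are evaluated at $|u|^2$. Both additional terms vanish where $|u|\geq1/2$.

\subsection{Clearing-out}
We use the following special case of the $\eta$-ellipticity theorem of Bethuel, Orlandi, and Smets \cite[Theorem 2]{BOS}. There is $\eta>0$ such that, if $\ve$ is small, if $w$ solves
$$
\Delta w+\ve^{-2}w(1-|w|^2)=i\,\mathbf c\cdot\nabla w+\mathbf d\,w\quad\text{in }B(0,1),
$$
where $\mathbf c$ is divergence-free and $\|\mathbf c\|_{C^{0,1}},\|\mathbf d\|_{C^{0,1}}\leq1$, and if $\int_{B(0,1)}e_\ve(w,0)\leq\eta|\log\ve|$, then $|w(0)|\geq3/4$.

\begin{lemma}\label{Lemma:clearing}
Let $y$ be a point for which $|x|$ stays bounded, and set
$$
\mathcal I=L^2\int_{B(y,L^{-2})}\frac12|\nabla_Au|^2+\frac1{4\ve^2}(1-|u|^2)^2 .
$$
Then $|u(y)|\geq3/4$ for small $\ve$, in each of the following cases:
\begin{enumerate}[leftmargin=*,font=\normalfont]
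\item $\mathcal I=o(1)$;
\item $\mathcal I=o(L)$ and $\curl\beta=0$ in $B(y,L^{-2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ball $B(y,1)$ meets $O(L)$ periods, so it carries an energy $O(L^2)$. In a Coulomb gauge for this ball, $\|A\|_{H^1}\leq CL$. By \eqref{EL}, $\|\Delta A\|_{L^2}\leq CL$, and therefore $|A|\leq CL$ in $B(y,1/2)$. Hence
$$
\Delta u+\ve^{-2}u(1-|u|^2)=f,\qquad|f|\leq C(L|\nabla u|+L^2).
$$
Elliptic estimates at the scale $\ve$ give $|\nabla u|\leq C/\ve$ in $B(y,1/3)$.

Let $E(t)=\frac1t\int_{B(y,t)}e_\ve(u,0)$. The Pohozaev identity gives
$$
E'(t)\geq-\frac1t\int_{B(y,t)}|f||\nabla u|\geq-CLE(t)-CL^3t^2 .
$$
Consequently $E(t)\leq C\mathcal I+o(1)$ for all $t\leq L^{-2}$. In case (1) we take $t=\ve$, and the conclusion follows from the gradient bound.

In case (2) we take $t=\ve^{1/3}$. Interpolating between the $L^2$ and $L^\infty$ bounds, we get $\|\Delta A\|_{L^4}\leq CL\ve^{-1/2}$, so that $|\nabla A|\leq CL\ve^{-1/2}$ near $y$. After rescaling $B(y,t)$ to the unit ball, $u$ solves an equation of the above form, with parameter $\ve^{2/3}$, and with coefficients $\mathbf c=2tA$ and $\mathbf d=t^2|A|^2$ that tend to $0$ in $C^{0,1}$. Its energy is $E(t)=o(L)$, and the result of \cite{BOS} applies.
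\end{proof}

Observe that the hypotheses on $\mathcal I$ are not affected if a field of size $O(L)$ is added to $A$.

\begin{lemma}[Choice of tori]\label{Lemma:tori}
Let $I\subset(0,\infty)$ be a compact interval with nonempty interior, and let $s_0>0$. Assume that $\{\dist(|x|,I)\leq s_0\}$ does not meet $\supp\mu_*$, and that $\curl\beta=0$ in a fixed neighborhood of $\{|x|\in I\}$. Then there is $t\in I$, depending on $\ve$, such that
\begin{equation}\label{maximal}
\frac1n\int_{\{||x|-t|<s\}}e'_\ve(u,A_*)\leq o(L)\,s\qquad\text{uniformly for }0<s\leq s_0,
\end{equation}
and $|u|\geq3/4$ in the collar $\{||x|-t|\leq L^{-2}\}$.
\end{lemma}

\begin{proof}
The estimate \eqref{maximal} follows from \eqref{small} and the Hardy-Littlewood maximal inequality in the variable $|x|$. A ball of radius $L^{-2}$ is smaller than a period. So \eqref{maximal}, with $s=2L^{-2}$, allows us to apply Lemma \ref{Lemma:clearing} (2) at every point of the collar.
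\end{proof}

\section{Removal of the vortices in the shells}\label{Sec:Surgery}

\begin{proposition}\label{Prop:shells}
For small $\ve$, we have $|u|\geq3/4$ in every shell $\Sigma_i$.
\end{proposition}

\begin{proof}
Fix $i$. We apply Lemma \ref{Lemma:tori}, with $s_0=2\de$, to choose
$$
t_1\in[\tau_i-3\de,\tau_i-2\de],\qquad t_2\in[\tau_i+2\de,\tau_i+3\de],
$$
and we set
$$
X=\{t_1<|x|<t_2\},\qquad X'=\{t_1+\tfrac14L^{-2}<|x|<t_2-\tfrac14L^{-2}\}.
$$
We will compare $(u,A)$ with a configuration that has no vortices in $X$. A function is said to be negligible in $L^p$ if $\frac1n\int|\cdot|^p$ is negligible.

\step{Step 1. Splitting of the magnetic field.}
Since $\tmu$ vanishes in the collars, the fields
$$
\mu_X=\tmu\one_X,\qquad\mu_I=\tmu-\mu_X
$$
are divergence-free. We define $H_X=Y*\mu_X$ and $H_I=Y*\mu_I$. By \eqref{trunc}, $\frac1n\int|\tmu|\leq CL$. Hence $H_I$ and its derivatives are bounded by powers of $L$ in $X$. The same holds for $H_X$ outside $X'$, with exponential decay in the distance to $X$.

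We apply Lemma \ref{Lemma:level} to $(u,A_*)$, with a cutoff whose gradient is supported in the collars. By \eqref{small},
\begin{equation}\label{muX}
\frac1n\int\zeta\cdot\mu_X=o(1)\qquad\text{for every fixed smooth axisymmetric field }\zeta .
\end{equation}
The flux of $\mu_X$ through a surface $\{\theta={\rm const}\}$ is $2\pi n$ times the difference between the integer values that the function \eqref{psieps} takes on the two collars. So $\frac1n\int\nabla\theta\cdot\mu_X\in4\pi^2\Z$, and \eqref{muX} implies
\begin{equation}\label{nopol}
\int\nabla\theta\cdot\mu_X=0 .
\end{equation}

Let $\mathcal S=\curl H-\tj$. By \eqref{EL}, $|\mathcal S|\leq C(1-|u|^2)(|\nabla_Au|+|\curl\beta|)$. H\"older's inequality shows that $\mathcal S$ is negligible in $L^{3/2}(\R^3)$. Since $-\Delta H+H=\tmu+\curl\mathcal S$, we have
\begin{equation}\label{split}
H=H_X+H_I+H_{\mathcal S},\qquad H_{\mathcal S}=\curl(Y*\mathcal S).
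\end{equation}
By the Calder\'on-Zygmund inequality, $H_{\mathcal S}$ and $\curl H_{\mathcal S}$ are negligible in $L^{3/2}(\R^3)$ too.

More is true near $\partial X$. In the collars we can locally write $u=|u|e^{i\varphi}$, with $|u|\geq3/4$ and $\diver(|u|^2(\nabla\varphi-A))=0$, in a gauge where $|A|\leq CL$. By Meyers' estimate \cite{Mey}, there is $p>2$ such that the integral per period of $|\tj|^p$ over the middle halves of the collars is bounded by a power of $L$. There $\mathcal S=(|u|^2-1)\tj$, so $\mathcal S$ is negligible in $L^2$ of these sets. Splitting $\mathcal S$ into this part and the remainder, we conclude that
\begin{equation}\label{L2small}
\mathcal S,\ H_{\mathcal S},\text{ and }\curl H_{\mathcal S}\text{ are negligible in }L^2(X\setminus X').
\end{equation}

\step{Step 2. The field of the other vortices.}
We claim that
\begin{equation}\label{HI}
\sup_X\Big|H_I-\frac L2H_*\Big|=o(L).
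\end{equation}
Fix $y\in X$ and a unit vector $e$. Let $\eta_1$ be a smooth cutoff, equal to $1$ within distance $\de/4$ of $X$ and to $0$ beyond distance $\de/2$.

Consider first the contribution of $(1-\eta_1)\tmu$ to $H_I(y)\cdot e$. The kernel is smooth on the support of $1-\eta_1$, so we may write $\tmu=\curl\tj+H$ and integrate by parts. In the coordinates $(x,R\phi)$, the fields $2\tj/L$ and $2H/L$ are locally bounded in $L^2$ and periodic with a vanishing period. By Proposition \ref{Prop:lower}, they converge weakly to $j_*$ and $H_*$. The energy in a unit ball at distance $s$ from $X$ is at most $C(1+s)L^2$, so the decay of $Y$ controls the tails. As $\eta_1=0$ on $\supp\mu_*$, this contribution is $\frac L2H_*(y)\cdot e+o(L)$, uniformly in $y$ and $e$.

The remaining part $\eta_1\mu_I$ is supported at distance at least $L^{-2}$ from $X$. We split it by a smooth dyadic partition of unity into pieces supported at distance between $s/2$ and $2s$ from $X$, with $L^{-2}\leq s\leq\de/2$. For each piece, we sum the test field $Y(y-\cdot)e$ over the $n$ rotations. This gives an $n$-symmetric field of size at most
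$$
\sum_{k=1}^nY(y-\mathcal R^k\cdot)\leq C\Big(\frac1s+L\log\frac2s\Big).
$$
By Lemma \ref{Lemma:level} and \eqref{maximal}, the piece contributes at most $o(1)\big(1+Ls\log\frac2s\big)$. The sum over $s$ is $o(L)$, which proves \eqref{HI}.

\step{Step 3. The competitor.}
Outside $X$ we use the configuration $(u,A_1)$, where
$$
A_1=A+\curl H_X .
$$
The field $A_1$ is also defined in $X\setminus X'$, and $\curl A_1=H-H_X$ outside $X'$. In the collars, the gauge transformation by $u/|u|$ turns $(u,A_1)$ into $(|u|,-\tj+\curl H_X)$. By \eqref{split},
$$
-\tj+\curl H_X=-\curl H_I+Z,\qquad Z=\mathcal S-\curl H_{\mathcal S},\qquad\curl Z=H_{\mathcal S}\quad\text{in }X\setminus X' .
$$
Let $\eta_2$ be a function of $|x|$ with values in $[0,1]$, equal to $1$ near $\partial X$ and to $0$ in $X'$, with $|\nabla\eta_2|\leq CL^2$. In $X$ we use the configuration
$$
(f,P)=\big(1-\eta_2(1-|u|),\ -\curl H_I+\eta_2Z\big).
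$$
The two configurations are gauge equivalent near $\partial X$. They therefore define a Hermitian line bundle over $\R^3$, with a connection and a section. This bundle is trivial, and we obtain a global configuration $(u',A')$, which we put in the Coulomb gauge. The rotation $\mathcal R$ lifts to the bundle and preserves the connection and the section. In the Coulomb gauge the lift is multiplication by a constant, and this constant is $1$ because the lift is the identity over the axis. So $(u',A')$ is $n$-symmetric.

Since $f\geq3/4$, the field $\tmu(u',A')$ vanishes in $X$. By \eqref{trunc}, it equals $\mu_I$ up to a negligible error, when integrated against fixed test fields. In view of \eqref{conv} and \eqref{muX}, $(u',A')$ satisfies \eqref{nbhd}, with the same center as $(u,A)$.

\step{Step 4. Comparison of the energies.}
We write $[V,W]_D=\int_D\curl V\cdot\curl W+V\cdot W$, and we use $\simeq$ and $\lesssim$ for relations that hold up to $n$ times a negligible quantity. In $X$ we set $a=A+\curl H_I$, so that $\curl a=H-H_I$. Expanding the squares gives
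$$
e_\ve(u,A)=e_\ve(u,a)+\curl H_I\cdot j+H_I\cdot H-\tfrac12|u|^2|\curl H_I|^2-\tfrac12|H_I|^2 .
$$
By Step 1, the fields $H$ and $j$ differ from $H_X+H_I$ and from its curl by terms that are negligible in $L^{3/2}$. Therefore
$$
\int_Xe_\ve(u,A)\simeq\int_Xe_\ve(u,a)+\tfrac12[H_I,H_I]_X+[H_I,H_X]_X .
$$
In the same way,
$$
\int_{X^c}e_\ve(u,A)\simeq\int_{X^c}e_\ve(u,A_1)+\tfrac12[H_X,H_X]_{X^c}+[H_I,H_X]_{X^c}.
$$
On the other hand, $|u|\leq f\leq1$ wherever $\eta_2\neq0$, and $\curl(-\curl H_I)=H_I$ in $X$. Using \eqref{L2small} and $|\nabla|u||\leq|\nabla_au|$, we find
$$
\int_Xe_\ve(f,P)\lesssim\int_{X\setminus X'}e_\ve(u,a)+\tfrac12[H_I,H_I]_X .
$$
Since $[H_I,H_X]_{\R^3}=\int H_I\cdot\mu_X$, these three relations yield
\begin{equation}\label{gain}
\int_{X'}e_\ve(u,a)+\int H_I\cdot\mu_X\lesssim F_\ve(u,A)-F_\ve(u',A').
\end{equation}

We turn to the penalization. The moment $\mathbf m$ changes by a negligible amount, because $\chi_0=0$ in $X$. Up to a negligible error, the flux $\Phi$ decreases by $\frac1{\pi L}\int\chi\nabla\phi\cdot\mu_X$, and both its values tend to $\Phi_0$. Recall that $\Theta'(\Phi_0)=-c_0/\sigma_0$ and that $n\nabla\phi=\frac{\sigma L}2\frac Rre_3$. By the mean value theorem, there is a number $c_\ve\to c_0$ such that $\pi nL$ times the decrease of $\Pi$ is
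$$
\simeq-\frac L2c_\ve\int\chi\frac Rr\,e_3\cdot\mu_X .
$$
We add this to \eqref{gain}, and use \eqref{nopol} and the minimality of $(u,A)$. We obtain
\begin{equation}\label{key}
\int_{X'}e_\ve(u,a)+\frac L2\int\zeta\cdot\mu_X\lesssim0,\qquad\text{where}\quad\zeta=\frac2LH_I-c_\ve\chi\frac Rr\,e_3-c_i\nabla\theta .
\end{equation}

\step{Step 5. Conclusion.}
By \eqref{HI}, \eqref{chi}, \eqref{pol}, and Lemma \ref{Lemma:radial} (2),
$$
\sup_X|\zeta|\leq\frac12+\frac1{10}+\frac1{10}+o(1)<\frac34 .
$$
The support of $\mu_X$ is at distance at least $\frac34L^{-2}$ from $\partial X'$. We may thus cut off $\zeta$ and apply Lemma \ref{Lemma:level} to $(u,a)$ in $X'$, with a large $K$. This gives
$$
\frac L2\left|\frac1n\int\zeta\cdot\mu_X\right|\leq\frac45\cdot\frac1n\int_{X'}e_\ve(u,a)+L^{-10}.
$$
Together with \eqref{key}, it follows that
$$
\frac1n\int_{X'}e_\ve(u,a)\leq CL^{-10}.
$$
Finally, $-\Delta H_I+H_I=0$ and $|H_I|\leq CL$ in $X$. Hence $|a-A|=|\curl H_I|\leq CL$ in a fixed neighborhood of $\Sigma_i$. Lemma \ref{Lemma:clearing} (1) now applies at every point of $\Sigma_i$, and the proposition is proved.
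\end{proof}

\section{Proof of the main results}\label{Sec:Main}

\subsection{Proof of Theorem \ref{Theorem1}}
\begin{proof}
Let $(u,A)$ be the minimizer of Section \ref{Sec:Pen}. By Proposition \ref{Prop:shells} and the continuity of $u$, we have $|u|>1/2$ in a neighborhood of the shells. The function $\chi$ is locally constant elsewhere. Hence $\Phi(\overline\tmu)$ is a fixed linear combination of the winding numbers of $u$ along the meridians of the shells. In particular, it does not change when the center is moved slightly.

We now keep $(u,A)$ fixed and vary the center $(z_0,R)$. The constraints remain satisfied, and the only term of $\F_\ve$ that changes is $|\mathbf m|^2$. By \eqref{conv}, the Jacobian matrix of $\mathbf m$ with respect to the center is
$$
-\int\nabla(\chi_0x)\,\overline\tmu_3=-\Phi_0\,{\rm Id}+o(1),
$$
which is invertible. Minimality therefore forces $\mathbf m=0$.

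It follows that $\curl\beta$ is supported in the shells, where $|u|\geq3/4$. So the additional terms in \eqref{EL} vanish identically, and $(u,A)$ solves \eqref{GL}. It is smooth in the Coulomb gauge, by elliptic regularity. The bounds on the energy follow from \eqref{conv}. For fixed $\ve$, they show that the energies tend to infinity with $n$, which gives infinitely many inequivalent solutions.

Finally, let $(u',A')$ be $n$-symmetric and close to $(u,A)$ in the sense of the statement. Then $|u'|>1/2$ near the shells, and $u'$ has the same winding numbers as $u$. By the implicit function theorem, there is a nearby center for which the moment of $(u',A')$ vanishes. With this center, $(u',A')$ is admissible and has the same penalization as $(u,A)$. Hence $F_\ve(u',A')\geq F_\ve(u,A)$.
\end{proof}

\subsection{Proof of Theorem \ref{Theorem2}}
\begin{proof}
The value of $R$ and item (1) follow from \eqref{conv}, since $\overline\mu-\overline\tmu\to0$.

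We now know that $\curl\beta=0$ outside the shells. So Lemma \ref{Lemma:tori} provides radii $t_1\in(a_0-d_0,a_0)$ and $t_2\in(a_0,a_0+\frac1{10})$, chosen in fixed compact subintervals, in whose collars $|u|\geq3/4$. As in \eqref{muX}, we may pass to the limit in integrals of $\overline\tmu$ over the regions bounded by these radii. The winding number along the meridians of $\{|x|=t_1\}$ is
$$
\frac L{4\pi}\int_{D_{t_1}}\overline\tmu_3=\frac L4\big(h_0(a_0-d_0)^2+o(1)\big).
$$
The winding numbers along the parallels of the two tori differ by $n$ times the integer
$$
\frac1{4\pi^2n}\int_{\{t_1<|x|<t_2\}}\nabla\theta\cdot\tmu .
$$
By \eqref{avg}, this integer tends to $\frac1{2\pi\sigma_0}\int\nabla\theta\cdot d\mu_*=1$. Hence it equals $1$ for small $\ve$.
\end{proof}

\begin{thebibliography}{DDMR}

\bibitem[ABO]{ABO} G. Alberti, S. Baldo, and G. Orlandi, \emph{Variational convergence for functionals of Ginzburg-Landau type}, Indiana Univ. Math. J. \textbf{54} (2005), 1411--1472.

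\bibitem[ACMM]{ACMM} L. Ambrosio, V. Caselles, S. Masnou, and J.-M. Morel, \emph{Connected components of sets of finite perimeter and applications to image processing}, J. Eur. Math. Soc. \textbf{3} (2001), 39--92.

\bibitem[AFP]{AFP} L. Ambrosio, N. Fusco, and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem[BBH]{BBH} F. Bethuel, H. Brezis, and F. H\'elein, \emph{Ginzburg-Landau vortices}, Birkh\"auser, 1994.

\bibitem[BC]{BC} M. S. Berger and Y. Y. Chen, \emph{Symmetric vortices for the Ginzberg-Landau equations of superconductivity and the nonlinear desingularization phenomenon}, J. Funct. Anal. \textbf{82} (1989), 259--295.

\bibitem[BJOS]{BJOS} S. Baldo, R. L. Jerrard, G. Orlandi, and H. M. Soner, \emph{Convergence of Ginzburg-Landau functionals in three-dimensional superconductivity}, Arch. Ration. Mech. Anal. \textbf{205} (2012), 699--752.

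\bibitem[BOS]{BOS} F. Bethuel, G. Orlandi, and D. Smets, \emph{Vortex rings for the Gross-Pitaevskii equation}, J. Eur. Math. Soc. \textbf{6} (2004), 17--94.

\bibitem[DDMR]{DDMR} J. D\'avila, M. del Pino, M. Medina, and R. Rodiac, \emph{Interacting helical vortex filaments in the three-dimensional Ginzburg-Landau equation}, J. Eur. Math. Soc. \textbf{24} (2022), 4143--4199.

\bibitem[Der]{Der} G. H. Derrick, \emph{Comments on nonlinear wave equations as models for elementary particles}, J. Math. Phys. \textbf{5} (1964), 1252--1254.

\bibitem[EHN]{EHN} M. Eto, Y. Hamada, and M. Nitta, \emph{Tying knots in particle physics}, Phys. Rev. Lett. \textbf{135} (2025).

\bibitem[FN]{FN} L. Faddeev and A. J. Niemi, \emph{Stable knot-like structures in classical field theory}, Nature \textbf{387} (1997), 58--61.

\bibitem[JMS]{JMS} R. Jerrard, A. Montero, and P. Sternberg, \emph{Local minimizers of the Ginzburg-Landau energy with magnetic field in three dimensions}, Comm. Math. Phys. \textbf{249} (2004), 549--577.

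\bibitem[JS]{JS} R. L. Jerrard and H. M. Soner, \emph{The Jacobian and the Ginzburg-Landau energy}, Calc. Var. Partial Differential Equations \textbf{14} (2002), 151--191.

\bibitem[JT]{JT} A. Jaffe and C. Taubes, \emph{Vortices and monopoles}, Birkh\"auser, 1980.

\bibitem[KS]{KS} R. V. Kohn and P. Sternberg, \emph{Local minimisers and singular perturbations}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{111} (1989), 69--84.

\bibitem[LY]{LY} F. Lin and Y. Yang, \emph{Existence of energy minimizers as stable knotted solitons in the Faddeev model}, Comm. Math. Phys. \textbf{249} (2004), 273--303.

\bibitem[Mey]{Mey} N. G. Meyers, \emph{An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations}, Ann. Scuola Norm. Sup. Pisa \textbf{17} (1963), 189--206.

\bibitem[MSZ]{MSZ} J. A. Montero, P. Sternberg, and W. P. Ziemer, \emph{Local minimizers with vortices in the Ginzburg-Landau system in three dimensions}, Comm. Pure Appl. Math. \textbf{57} (2004), 99--125.

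\bibitem[PS]{PS} A. Pigati and D. Stern, \emph{Minimal submanifolds from the abelian Higgs model}, Invent. Math. \textbf{223} (2021), 1027--1095.

\bibitem[PW]{PW} L. E. Payne and H. F. Weinberger, \emph{Some isoperimetric inequalities for membrane frequencies and torsional rigidity}, J. Math. Anal. Appl. \textbf{2} (1961), 210--216.

\bibitem[RGB]{RGB} F. N. Rybakov, J. Garaud, and E. Babaev, \emph{Stable Hopf-Skyrme topological excitations in the superconducting state}, Phys. Rev. B \textbf{100} (2019), 094515.

\bibitem[Riv]{Riv} T. Rivi\`ere, \emph{Line vortices in the $U(1)$-Higgs model}, ESAIM Control Optim. Calc. Var. \textbf{1} (1995/96), 77--167.

\bibitem[Rom]{Rom} C. Rom\'an, \emph{Three dimensional vortex approximation construction and $\ve$-level estimates for the Ginzburg-Landau functional}, Arch. Ration. Mech. Anal. \textbf{231} (2019), 1531--1614.

\bibitem[RSS]{RSS} C. Rom\'an, E. Sandier, and S. Serfaty, \emph{Vortex lines interaction in the three-dimensional magnetic Ginzburg-Landau model}, arXiv:2510.14910.

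\bibitem[SS]{SS} E. Sandier and S. Serfaty, \emph{Vortices in the magnetic Ginzburg-Landau model}, Birkh\"auser, 2007.

\bibitem[SzN]{SzN} B. Sz.-Nagy, \emph{\"Uber Parallelmengen nichtkonvexer ebener Bereiche}, Acta Sci. Math. (Szeged) \textbf{20} (1959), 36--47.

\end{thebibliography}
\end{document}
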